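\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\sv}{\operatorname{sv}}

\title[A local formula for the simplicial volume]{A local formula for the simplicial volume\\
of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Simplicial volume, proportionality principle, continuous bounded cohomology,
Benjamini--Schramm convergence}

\begin{document}

\begin{abstract}
Let $M$ be a complete Riemannian manifold of finite volume whose sectional curvature lies between
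two negative constants. We prove that the simplicial volume of $M$ is the integral over $M$ of a
continuous function of the pointed universal covering. This function depends only on the dimension
and on the curvature bounds.

As a consequence, Gromov's proportionality principle is stable in negative curvature: the ratio
between simplicial and Riemannian volume is continuous under Benjamini--Schramm convergence. We also
show that one continuous bounded cocycle and one smearing kernel are almost optimal for all these
manifolds simultaneously.
\end{abstract}

\maketitle

\section{Preliminaries and statements}

We fix an integer $n\geq 3$ and a real number $\Lambda\geq 1$. A Riemannian $n$--manifold is
\emph{pinched} if it is connected, oriented and complete, with sectional curvature in
$[-\Lambda^2,-1]$. Isometries are always assumed to preserve the orientation. The letter $C$ stands
for positive constants which depend only on $n$ and $\Lambda$, and may change from line to line.

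\subsection{The proportionality principle}
The \emph{simplicial volume} $\|M\|$ of an oriented manifold $M$ is the infimum of $\sum|a_j|$ over
the real, locally finite fundamental cycles $\sum a_j\sigma_j$ of $M$. For closed Riemannian
manifolds, the ratio $\|M\|/\Vol(M)$ is determined by the Riemannian universal covering. This
principle is due to Gromov and Thurston~\cite{Gromov,Thurston}. Complete proofs were given by
L\"oh~\cite{Loh} via measure homology, and by Bucher-Karlsson~\cite{Bucher} and
Frigerio~\cite{Frigerio} via continuous cohomology. For open manifolds see~\cite{LS,Fra,KK}.

These proofs average over the isometry group of the universal covering, so they only compare
manifolds whose coverings are exactly isometric. In variable curvature that group is usually
discrete, and then the principle says no more than multiplicativity under finite coverings.

For surfaces much more is true. If $M$ is a closed surface of curvature $K<0$, then
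$\|M\|=-\frac1\pi\int_M K$, so the simplicial volume is a sum of contributions from the geometry
around each point. We prove that this remains true in every dimension.

\subsection{The local formula}
Let $\X_0$ be the closure, in the pointed Lipschitz topology, of the set of isometry classes of
pointed simply connected pinched manifolds. It is a compact metrizable space, in which two points
are close if large balls around the basepoints are almost isometric (see
Subsection~\ref{spaces:sub}). If $M$ is pinched and $x\in M$, any lift $\widetilde x$ of $x$ to the
universal covering gives the same point $(\widetilde M,\widetilde x)$ of $\X_0$.

\begin{teo}\label{main:teo}
There is a continuous function $s\colon\X_0\to\R$ such that
$$
\|M\|=\int_M s(\widetilde M,\widetilde x)\,dx
$$
for every pinched manifold $M$ of finite volume.
\end{teo}

No bound on the injectivity radius or on the derivatives of the curvature is required. If $v_n$ is
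the volume of the regular ideal simplex, then necessarily $s(\mathbb H^n)=1/v_n$.

Let $\mu_M$ be the push-forward of the volume measure of $M$ under the map
$x\mapsto(\widetilde M,\widetilde x)$. We say that a sequence $M_j$ \emph{converges in the sense of
Benjamini--Schramm} if the probability measures $\mu_{M_j}/\Vol(M_j)$ converge weakly. Note that
this condition involves only balls in the universal coverings.

\begin{cor}\label{BS:cor}
Let $M_j$ be pinched manifolds of finite volume which converge in the sense of Benjamini--Schramm.
Then $\|M_j\|/\Vol(M_j)$ converges, and its limit depends only on the limit measure. If this measure
is $\mu_M/\Vol(M)$ for a pinched manifold $M$, the limit is $\|M\|/\Vol(M)$. In particular, if it is
concentrated on $\mathbb H^n$, the limit is $1/v_n$.
\end{cor}

A second consequence is that manifolds which share most of their geometry have almost the same
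simplicial volume, however different their fundamental groups may be.

\begin{cor}\label{cut:cor}
For every $\varepsilon>0$ there is $R>0$ with the following property. Let $M,M'$ be pinched
manifolds of finite volume, let $U\subseteq M$ be an open set which is isometric to an open subset
of $M'$, and let $V$ be the set of points whose closed $R$--ball lies in $U$. Then
$$
\big|\,\|M\|-\|M'\|\,\big|\leq \varepsilon\Vol(V)+C\,\big(\Vol(M)+\Vol(M')-2\Vol(V)\big).
$$
\end{cor}

\subsection{Universal cocycles and cycles}
The simplicial volume of hyperbolic manifolds is computed by means of two objects which do not
depend on the manifold: the volume cocycle of $\mathbb H^n$, and Thurston's smearing of a large
regular simplex. Both have substitutes in variable curvature. Let $\X_k$ be defined like $\X_0$, but
with $k+1$ marked points.

\begin{teo}\label{univ:teo}
For every $\varepsilon>0$ there are a continuous function $c\colon\X_n\to[-1,1]$ and a continuous
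compactly supported function $W\colon\X_n\to\R$ such that the following hold for every pinched
manifold $M=\Gamma\backslash X$ of finite volume, where $X=\widetilde M$.
\begin{enumerate}
\item The function $c(X,\cdot)$ is a cocycle on $X^{n+1}$. If $M$ is closed, the associated
continuous singular cocycle $c_M$ satisfies
$\langle c_M,[M]\rangle\geq\|M\|-\varepsilon\Vol(M)$.
\item The measure $W(X,\sigma)\,d\sigma$ on $\Gamma\backslash X^{n+1}$ is a cycle of total variation
at most $\|M\|+\varepsilon\Vol(M)$. Rounding its vertices to a discrete set and straightening gives
a fundamental cycle of $M$.
\end{enumerate}
\end{teo}

The main difficulty is that an efficient fundamental cycle may consist of very large simplices,
which depend on the global structure of $M$. Subdividing them destroys all control on the norm. We
construct a chain map which replaces any $n$--simplex by a combination of simplices of diameter at
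most $L$, of total weight at most $1+C/\log L$ (Theorem~\ref{short:teo}). The essential point is
that this constant tends to $1$.

\subsection{Earlier work}
Integrals of local quantities were known to bound the simplicial volume from above and from below;
see~\cite{Gromov,IY}, \cite{CW} and the recent preprint~\cite{OpenAI}. The closest antecedent of
Corollary~\ref{BS:cor} known to us is due to Frigerio and Pagliantini~\cite{FP}: for hyperbolic
manifolds whose geodesic boundary is small compared with the volume, the ratio $\|M\|/\Vol(M)$ is
close to $1/v_n$. For Betti numbers, Benjamini--Schramm continuity in nonpositive curvature is
studied in~\cite{ABBG}.

Several of our tools are borrowed. Measure chains go back to Thurston~\cite{Thurston}, and smoothing
by families of probability measures to Gromov~\cite{Gromov}. Unimodular measures on spaces of
manifolds are treated in~\cite{AB}, and the invariant we attach to them is a variant of Connes'
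simplicial volume of measured foliations~\cite{Gromov2}. In Section~\ref{short:sec} we average along
geodesics, as in proofs of boundary amenability~\cite{Adams}, and we exploit exponential convergence
of geodesics, as in Mineyev's straightening~\cite{Mineyev}.

Our results have two limitations. The function $s$ comes from the Hahn--Banach theorem and is not
explicit. Moreover, the strictly negative upper bound on the curvature is used in an essential way.
We do not know whether Theorem~\ref{main:teo} holds in nonpositive curvature, and we make no
progress on Gromov's conjecture that nonpositive curvature and negative Ricci curvature force
$\|M\|>0$ (see~\cite{CW}).

\subsection{Plan of the paper}
Section~\ref{chains:sec} introduces a chain complex which contains the chains of all pinched
manifolds at once. In Section~\ref{short:sec} we construct the chain map that shortens simplices.
In Section~\ref{uni:sec} we define the simplicial volume of a unimodular measure, and we express it
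both as an infimum and as a supremum of continuous linear functions. The results stated above are
deduced in Section~\ref{proofs:sec}. Section~\ref{ex:sec} shows that Corollary~\ref{BS:cor} fails if
the curvature assumption is dropped.

\section{Chains on the space of Hadamard manifolds}\label{chains:sec}

\subsection{The spaces $\X_k$}\label{spaces:sub}
Consider pairs $(X,\sigma)$, where $X$ is an oriented $n$--manifold with a complete continuous
Riemannian metric and $\sigma=(p_0,\ldots,p_k)\in X^{k+1}$. A sequence
$(X_j,p_{j,0},\ldots,p_{j,k})$ converges to $(X,\sigma)$ in the \emph{pointed Lipschitz topology} if,
for every large $r$ and every $\varepsilon>0$, there is eventually an orientation-preserving
$(1+\varepsilon)$--bi-Lipschitz embedding $f_j\colon B(p_0,r)\to X_j$ with
$d(f_j(p_i),p_{j,i})\leq\varepsilon$ for all $i$.

Let $\HH$ be the class of limits of simply connected pinched manifolds. Let $\X_k$ be the space of
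isometry classes of pairs $(X,\sigma)$ with $X\in\HH$ and $\sigma\in X^{k+1}$, and let
$\X_k^r\subseteq\X_k$ be the subset where $\sigma$ has diameter at most $r$. Simply connected pinched
manifolds have bounded curvature and infinite injectivity radius. Hence, by the Cheeger--Gromov
compactness theorem~\cite{GW,Petersen}, each $\X_k^r$ is compact and metrizable.

Every $X\in\HH$ is a proper ${\rm CAT}(-1)$ space, and the volume of its balls of radius $r$ lies
between two positive constants depending only on $n,\Lambda,r$. Distances, geodesics and volume
measures pass to Lipschitz limits. In particular, integrating a function in $C_c(\X_{k+1})$ over one
of the marked points gives a function in $C_c(\X_k)$.

We will integrate forms $u_0\,du_1\wedge\cdots\wedge du_k$, where the $u_i$ are Lipschitz functions
on a $k$--dimensional polytope, or compactly supported Lipschitz functions on an oriented
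$k$--manifold. Such integrals satisfy Stokes' formula, and they are continuous under uniform
convergence of the $u_i$ with bounded Lipschitz constants and supports (see \cite[4.1]{Federer}).

\subsection{Measure chains and natural operators}
For $X\in\HH$, let $\C_k(X)$ be the space of compactly supported finite signed Borel measures on
$X^{k+1}$. Let $\C_k$ be the corresponding space of measures on $\X_k$, and let $\C_k^r$ be the
subspace of those supported in $\X_k^r$. Thus $\C_k^r$ is the dual of $C(\X_k^r)$. All these spaces
carry the total variation norm and the boundary operator $\partial=\sum(-1)^i\partial_i$, where
$\partial_i$ forgets the $i$--th point. We identify a tuple with its Dirac mass, and an integrable
function on $X^{k+1}$ with the measure having that density. If $p\in X$, the cone $p*u$ on a chain
$u\in\C_k(X)$ is obtained by inserting $p$ as the first entry.

\begin{defn}
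A \emph{natural operator} $A$ assigns to every $X\in\HH$ and every
$\sigma=(p_0,\ldots,p_k)\in X^{k+1}$ a chain $A(\sigma)\in\C_l(X)$, so that:
\begin{itemize}
\item $A$ commutes with isometries;
\item on each $\X_k^r$, the norm of $A(\sigma)$ is bounded, and so is the distance from $p_0$ of the
entries of the tuples in its support;
\item for every continuous $f\colon\X_{k+l+1}\to\R$, the integral
$\int f(X,\sigma,\tau)\,dA(\sigma)(\tau)$ is a continuous function on $\X_k$.
\end{itemize}
A \emph{natural chain map} is a sequence of natural operators with $l=k$ which commutes with
$\partial$ and takes points to measures of total mass $1$.
\end{defn}

By integration, a natural operator defines linear maps $\C_k(X)\to\C_l(X)$ and $\C_k\to\C_l$, of norm
at most $\sup_\sigma\|A(\sigma)\|$. The second one is weak--$*$ continuous from each $\C_k^r$ to some
$\C_l^{r'}$.

\begin{lemma}\label{hom:lemma}
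If $A,B$ are natural chain maps, there are natural operators $h$ such that
$A-B=\partial h+h\partial$.
\end{lemma}
\begin{proof}
Set inductively $h(\sigma)=p_0*(A\sigma-B\sigma-h\partial\sigma)$. The chain in brackets is a cycle,
and has total mass zero if $\sigma$ is a point. Therefore it is the boundary of its cone.
\end{proof}

\subsection{Families of probability densities}
For $u_0,\ldots,u_k\in L^1(X)$, let $u_0\wedge\cdots\wedge u_k$ be the function
$\det(u_i(y_j))/(k+1)!$ on $X^{k+1}$. Its norm is at most $\prod\|u_i\|$.

Let $Q\subseteq\R^k$ be an oriented polytope. Let $\Phi\colon Q\times X\to[0,\infty)$ be a compactly
supported Lipschitz function such that every $\Phi(t,\cdot)$ is a probability density. We define
$$
I(\Phi)=k!\int_Q\Phi\wedge\frac{\partial\Phi}{\partial t_1}\wedge\cdots\wedge
\frac{\partial\Phi}{\partial t_k}\,dt\ \in\ \C_k(X).
$$
Writing $\Phi_i=\Phi(\cdot,y_i)$, the value of $I(\Phi)$ at $(y_0,\ldots,y_k)$ is
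\begin{equation}\label{I:eq}
\frac1{k+1}\sum_{i=0}^k(-1)^i\int_Q\Phi_i\,d\Phi_0\wedge\cdots\wedge\widehat{d\Phi_i}\wedge\cdots
\wedge d\Phi_k .
\end{equation}
Since $I(\Phi)$ is alternating, its boundary is $k+1$ times its integral over $y_0$. We have
$\int\Phi_0\,dy_0=1$ and $\int d\Phi_0\,dy_0=0$, so the value of $\partial I(\Phi)$ at
$(y_1,\ldots,y_k)$ is $\int_Qd\Phi_1\wedge\cdots\wedge d\Phi_k$. Stokes' formula now gives
\begin{equation}\label{stokes:eq}
\partial I(\Phi)=I(\Phi|_{\partial Q}).
\end{equation}

For $x\in X$, let $\varphi_x$ be the probability density proportional to $\max\{0,1-d(x,\cdot)\}$.
The function $\varphi_x(y)$ is $C$--Lipschitz in both variables, and
$\|\varphi_x-\varphi_{x'}\|\leq C\,d(x,x')$. Let $\str(\sigma)\colon\Delta^k\to X$ be the straight
simplex with vertices $\sigma$, defined by iterated geodesic coning. Its Lipschitz constant is
bounded in terms of $k$ and of the diameter of $\sigma$. We obtain two natural chain maps
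$$
S(\sigma)=\varphi_{p_0}\otimes\cdots\otimes\varphi_{p_k},\qquad
E(\sigma)=I(\varphi\circ\str(\sigma)).
$$
Indeed, by Subsection~\ref{spaces:sub} the densities $S(\sigma)(y)$ and $E(\sigma)(y)$ are continuous
functions on $\X_{2k+1}$. Clearly $\|S(\sigma)\|=1$.

\begin{lemma}\label{E:lemma}
For every $\sigma\in X^{k+1}$, the chain $E(\sigma)$ is supported on tuples of diameter at most $2$.
Moreover:
\begin{enumerate}
\item if $k=1$, then $E(\sigma)=\int_{[p_0,p_1]}e_x\,dx$, where the integral is with respect to arc
length, $\|e_x\|\leq C$, and $e_x$ is supported on pairs of points within distance $1$ of $x$;
\item if $2\leq k\leq n$, then $\|E(\sigma)\|\leq C$;
\item if $k>n$, then $E(\sigma)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion and (1) follow from the definition.

Since $\|E(\sigma)\|$ is continuous on $\X_k$, it suffices to prove (2) when $X$ is a smooth pinched
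manifold. The map $x\mapsto\varphi_x$ is $C$--Lipschitz into $L^1(X)$. Evaluating the integrand of
$I$ in an orthonormal basis which diagonalizes the pull-back metric, we get
$\|E(\sigma)\|\leq C\operatorname{vol}_k(\str(\sigma))$. In curvature at most $-1$, the volume of a
straight $k$--simplex with $k\geq2$ is bounded in terms of $k$ only~\cite{Gromov,IY}.

If $k>n$, any $k$ of the functions $\Phi_i$ in~\eqref{I:eq} define a Lipschitz map to $\R^k$ which
factors through $X$. Its image has measure zero, so its Jacobian vanishes almost everywhere.
\end{proof}

\begin{lemma}\label{closed:lemma}
For every $L$, the space $\mathcal B^L=\C_n^L\cap\partial\C_{n+1}$ is weak--$*$ closed in $\C_n^L$.
\end{lemma}
\begin{proof}
By Lemma~\ref{hom:lemma} we may write ${\rm Id}-E=\partial h+h\partial$. If $z=\partial b$ with
$b\in\C_{n+1}$, then $Ez=\partial Eb=0$ by Lemma~\ref{E:lemma}--(3), so $z=\partial hz$. Hence
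$\mathcal B^L$ is the kernel of the weak--$*$ continuous map ${\rm Id}-\partial h$ on $\C_n^L$.
\end{proof}

\section{Shortening simplices}\label{short:sec}

In this section we prove the following result.

\begin{teo}\label{short:teo}
For every sufficiently large $L$ there is a natural chain map $T$ such that, for every $X\in\HH$ and
$\sigma\in X^{n+1}$, the chain $T(\sigma)$ is supported on tuples of diameter at most $L$ and
$$
\|T(\sigma)\|\leq1+\frac C{\log L}.
$$
\end{teo}

The idea is to look at $\sigma$ from its centre, and to cut the geodesics leading to the vertices at
a distance comparable to $R$. The faces of $\sigma$ have centres of their own, so correction terms
are needed in order to get a chain map. These terms are small if the centres are much closer than
$R$, and they almost cancel if the centres are much farther apart than $R$. Thus each simplex has
essentially one bad scale, whose effect disappears when we average over many scales.

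\subsection{Centres}
We write $(p|q)_x=\frac12(d(x,p)+d(x,q)-d(p,q))$ for the Gromov product. For a tuple
$\tau=(p_0,\ldots,p_k)$ with $k\geq1$ we set
$$
g_\tau(x)=\max_{i\neq l}\,(p_i|p_l)_x,\qquad D(\tau)=\min_{x\in X} g_\tau(x).
$$
The function $g_\tau$ is nonnegative, proper, convex and $1$--Lipschitz. The \emph{centre} $o(\tau)$
is the circumcentre of the compact convex set $\{g_\tau\leq D(\tau)+1\}$. It belongs to this set, so
$$
g_\tau(o(\tau))\leq D(\tau)+1 .
$$
Sublevel sets of a proper convex function above its minimum vary continuously, and so do their
circumcentres. Hence $(X,\tau,o(\tau))$ depends continuously on $(X,\tau)$. For a single point we set
$o(p)=p$.

\begin{lemma}\label{centre:lemma}
There is a universal constant $\delta>0$ such that
\begin{equation}\label{four:eq}
(p|r)_x\geq\min\{(p|q)_x,(q|r)_x\}-\delta
\end{equation}
for all $p,q,r,x\in X$, and such that every tuple $\tau$ with at least three entries satisfies
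\begin{equation}\label{growth:eq}
g_\tau(x)\geq D(\tau)+\tfrac12\,d(x,o(\tau))-\delta\qquad\text{for every }x\in X.
\end{equation}
\end{lemma}
\begin{proof}
Inequality~\eqref{four:eq} is the Gromov hyperbolicity of ${\rm CAT}(-1)$ spaces
(see~\cite[III.H.1]{BH}). We use two consequences of hyperbolicity. Both hold with no error in a
tree, and therefore hold up to a universal additive constant in $X$, by tree approximation. First,
if $\rho$ is a triple and $m$ is a point at uniformly bounded distance from the three sides of the
triangle $\rho$, then $g_\rho=d(\cdot,m)+O(1)$. Second, if $w$ is the midpoint of $[x,y]$, then
$$
d(w,m)\leq\max\{d(x,m),d(y,m)\}-\tfrac12d(x,y)+O(1).
$$
Take $y=o(\tau)$, and choose a triple $\rho$ in $\tau$ with $g_\rho(w)=g_\tau(w)$. Since
$g_\rho\leq g_\tau$ and $g_\tau(y)\leq g_\tau(x)+1$, we get
$$
D(\tau)\leq g_\rho(w)\leq g_\tau(x)-\tfrac12d(x,y)+O(1).\qedhere
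$$
\end{proof}

\subsection{Truncating geodesics}
Let $R\geq1$. For $x,p\in X$, let $\gamma_{x,p}\colon[0,\infty)\to X$ be the unit speed geodesic from
$x$ to $p$, kept constant after it reaches $p$. We define a probability density by
$$
\pi_x(p)=\frac1R\int_R^{2R}\varphi_{\gamma_{x,p}(s)}\,ds .
$$
It is supported within distance $2R+1$ of $x$.

\begin{lemma}\label{pi:lemma}
For all $x,x',p,p'\in X$ we have
$$
\|\pi_x(p)-\pi_{x'}(p)\|\leq\frac CR\,d(x,x'),\qquad
\|\pi_x(p)-\pi_x(p')\|\leq C\,e^{2R-(p|p')_x}.
$$
\end{lemma}
\begin{proof}
In $\mathbb H^2$, two points on the sides of an angle $\theta$, both at distance $u$ from its vertex,
are at distance $\ell$ with $\sinh(\ell/2)=\sinh u\,\sin(\theta/2)$.

For the first inequality we may assume that $d=d(x,x')\leq1$ and that
$a=d(x',p)-d(x,p)\in[0,d]$. The points $\gamma_{x,p}(s)$ and $\gamma_{x',p}(s+a)$ are equidistant
from $p$, and for $s=0$ their comparison points are at distance at most $2d$. By comparison, their
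distance is at most $2e^{-s}\sinh d\leq3e^{-s}d$ for every $s\geq0$. Shifting the interval of
integration by $a$ costs at most $2a/R$. Hence
$\|\pi_x(p)-\pi_{x'}(p)\|\leq Ce^{-R}d+2d/R$.

For the second inequality we may assume that $g=(p|p')_x\geq2R$. The comparison angle $\theta$ at $x$
satisfies
$$
\sin^2\frac\theta2=\frac{\sinh(d(x,p)-g)\,\sinh(d(x,p')-g)}{\sinh d(x,p)\,\sinh d(x,p')}\leq e^{-2g}.
$$
Hence $d(\gamma_{x,p}(s),\gamma_{x,p'}(s))\leq e^{s-g}$ for $s\leq2R$, and the claim follows.
\end{proof}

Given tuples $\xi=(x_0,\ldots,x_j)$ and $\tau=(p_0,\ldots,p_k)$, we define
$$
P(\xi;\tau)=I(\Phi)\in\C_{j+k}(X),\qquad
\Phi(s,t)=\sum_{a,i}s_a\,t_i\,\pi_{x_a}(p_i),\quad(s,t)\in\Delta^j\times\Delta^k ,
$$
and we extend $P$ linearly to measure chains in the first variable and to finite chains in the
second. The chain $P(\xi;\tau)$ is alternating in $\tau$. By~\eqref{stokes:eq},
\begin{equation}\label{P:eq}
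\partial P(\xi;\tau)=P(\partial\xi;\tau)+(-1)^jP(\xi;\partial\tau),
\end{equation}
where $\partial$ vanishes in degree zero.

\begin{lemma}\label{P:lemma}
Suppose that $\xi$ has diameter at most $2$ and that $j+k\leq n+1$. Then $P(\xi;\tau)$ is supported on
tuples of diameter at most $4R+6$, and:
\begin{enumerate}
\item $\|P(\xi;\tau)\|\leq1$ if $j=0$, and $\|P(\xi;\tau)\|\leq CR^{-j}$ in general;
\item $\|P(\xi;\tau)\|\leq C\,e^{2R-g_\tau(x_0)}$ if $k\geq1$;
\item if $\tau'$ is obtained from $\tau$ by replacing an entry $p$ with $p'$, then
$$\|P(\xi;\tau)-P(\xi;\tau')\|\leq C\,e^{2R-(p|p')_{x_0}}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
All the densities $\Phi(s,t)$ are supported within distance $2R+3$ of $x_0$. If $j=0$, then
$P(\xi;\tau)=\pi_{x_0}(p_0)\wedge\cdots\wedge\pi_{x_0}(p_k)$, which has norm at most $1$. In general,
using $s_1,\ldots,s_j,t_1,\ldots,t_k$ as coordinates,
$$
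\frac{\partial\Phi}{\partial s_a}=\sum_it_i\big(\pi_{x_a}(p_i)-\pi_{x_0}(p_i)\big),\qquad
\frac{\partial\Phi}{\partial t_i}=\sum_as_a\big(\pi_{x_a}(p_i)-\pi_{x_a}(p_0)\big).
$$
These derivatives have norm at most $2$, and by Lemma~\ref{pi:lemma} those of the first kind have norm
at most $C/R$. This gives (1). For (2), reorder $\tau$ so that $g_\tau(x_0)=(p_0|p_1)_{x_0}$, and apply
the second inequality of Lemma~\ref{pi:lemma} to $\partial\Phi/\partial t_1$. In the situation of (3),
the same inequality shows that $\Phi$ and each of its first derivatives change by at most
$Ce^{2R-(p|p')_{x_0}}$, and we conclude by multilinearity.
\end{proof}

\subsection{The chain map at scale $R$}
Consider finite linear combinations of symbols $\xi\otimes\tau$, with the differential
$\mathfrak d(\xi\otimes\tau)=\partial\xi\otimes\tau+(-1)^j\xi\otimes\partial\tau$, where
$\xi\in X^{j+1}$. We let cones act on the first factor, and define inductively
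$$
\Theta(\sigma)=o(\sigma)\otimes\sigma+o(\sigma)*\Theta(\partial\sigma).
$$
If $K$ is the cone with vertex $o$, then $\mathfrak dK+K\mathfrak d$ fixes $\xi\otimes\tau$ when
$j\geq1$, and takes it to $\xi\otimes\tau-o\otimes\tau$ when $j=0$. Assuming by induction that
$\mathfrak d\Theta(\partial\sigma)=0$, we get
$$
\mathfrak d\Theta(\sigma)=o(\sigma)\otimes\partial\sigma+\Theta(\partial\sigma)
-o(\sigma)\otimes\partial\sigma=\Theta(\partial\sigma).
$$
Let $T_R(\sigma)$ be obtained from $\Theta(\sigma)$ by replacing every symbol $\xi\otimes\tau$ with
$P(E(\xi);\tau)$. By~\eqref{P:eq}, $T_R$ commutes with $\partial$. All its ingredients depend
continuously on $(X,\sigma)$, so $T_R$ is a natural chain map. In degree $n$ its values are supported on
tuples of diameter at most $4R+6$.

\begin{prop}\label{scale:prop}
Let $R\geq R_0=6\delta+6$ and $\sigma\in X^{n+1}$. Then
$$
\|T_R(\sigma)\|\leq1+C\,\frac{D(\sigma)+1}R .
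$$
If $D(\sigma)\geq20R$, then $\|T_R(\sigma)\|\leq1+C/R$.
\end{prop}
\begin{proof}
Write $\sigma=(p_0,\ldots,p_n)$, $\tau_i=\partial_i\sigma$, $o=o(\sigma)$, $o_i=o(\tau_i)$, and
$$
u_i=P(E(o,o_i);\tau_i).
$$
The term of $\Theta(\sigma)$ with $j=0$ contributes to $T_R(\sigma)$ a chain of norm at most $1$. The
terms with $j=1$ contribute $\sum(-1)^iu_i$. There are at most $C$ other terms, and by
Lemmas~\ref{E:lemma}--(2) and~\ref{P:lemma}--(1) each of them contributes at most $CR^{-2}$. Therefore
\begin{equation}\label{split:eq}
\|T_R(\sigma)\|\leq1+\Big\|\sum_{i=0}^n(-1)^iu_i\Big\|+\frac C{R^2}.
\end{equation}

Since $n\geq3$, inequality~\eqref{growth:eq} applies to every face $\tau_i$. We have
$g_{\tau_i}(o)\leq g_\sigma(o)\leq D(\sigma)+1$, so $d(o,o_i)\leq2D(\sigma)+C$.
Lemmas~\ref{E:lemma}--(1) and~\ref{P:lemma}--(1) now give $\|u_i\|\leq C(D(\sigma)+1)/R$, which proves the
first assertion.

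From now on we suppose that $D(\sigma)\geq20R$. We call an index $i$ \emph{critical} if $D(\tau_i)<3R$.

\smallskip\noindent\emph{Step 1: noncritical indices give small terms.}
If $i$ is not critical, then by~\eqref{growth:eq} we have $g_{\tau_i}\geq3R+s/2-\delta$ at distance $s$
from $o_i$. By Lemmas~\ref{E:lemma}--(1) and~\ref{P:lemma}--(2),
$$
\|u_i\|\leq C\int_0^\infty e^{-R-s/2}\,ds\leq Ce^{-R}.
$$

\smallskip\noindent\emph{Step 2: every critical index has a partner.}
Let $i$ be critical. Then $g_{\tau_i}(o_i)\leq3R+1$, whereas $g_\sigma(o_i)\geq20R$. So there is an index
$j\neq i$ with
\begin{equation}\label{partner:eq}
(p_i|p_j)_{o_i}\geq20R .
\end{equation}
If $d(x,o_i)\leq R$, then $(p_i|p_j)_x\geq19R$ and $g_{\tau_i}(x)\leq4R+1$. Two applications
of~\eqref{four:eq} give
$$
\big|(p_i|p_l)_x-(p_j|p_l)_x\big|\leq\delta\qquad\text{for every }l\neq i,j .
$$
Thus on the closed $R$--ball around $o_i$ we have $|g_{\tau_i}-g_{\tau_j}|\leq\delta$, and $\{i,j\}$ is
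the only pair which realizes the maximum defining $g_\sigma$.

If $d(x,o_i)=R_0$, then~\eqref{growth:eq} yields
$$
g_{\tau_j}(x)\geq D(\tau_i)+\tfrac12R_0-2\delta=D(\tau_i)+\delta+3>g_{\tau_j}(o_i)+1 .
$$
By convexity, $g_{\tau_j}(x)>g_{\tau_j}(o_i)+1$ whenever $d(x,o_i)\geq R_0$. But
$g_{\tau_j}(o_j)\leq g_{\tau_j}(o_i)+1$, so
\begin{equation}\label{near:eq}
d(o_i,o_j)\leq R_0 .
\end{equation}
In particular, $\{i,j\}$ is the only pair realizing $g_\sigma(o_i)$, and also the only pair realizing
$g_\sigma(o_j)$. So it is determined by either of its elements. It follows that the pairs attached to two
critical indices are equal or disjoint.

\smallskip\noindent\emph{Step 3: the terms of a pair almost cancel.}
Let $i,j$ be as in Step 2, and set $u_j'=P(E(o,o_i);\tau_j)$ and $\eta=E(o,o_i,o_j)$. We have
$\partial\eta=E(o_i,o_j)-E(o,o_j)+E(o,o_i)$, so~\eqref{P:eq} gives
$$
u_j-u_j'=P(E(o_i,o_j);\tau_j)-\partial P(\eta;\tau_j)+P(\eta;\partial\tau_j).
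$$
The first summand has norm at most $C/R$ by~\eqref{near:eq}. The other two have norm at most $C/R^2$,
because $\eta$ has degree two and $\|\eta\|\leq C$. Hence $\|u_j-u_j'\|\leq C/R$.

Let $\tau'$ be obtained from $\tau_i$ by replacing $p_j$ with $p_i$. It is a reordering of $\tau_j$ by a
permutation of sign $(-1)^{i+j+1}$. Therefore
$$
(-1)^iu_i+(-1)^ju_j'=(-1)^i\int_{[o,o_i]}\big(P(e_x;\tau_i)-P(e_x;\tau')\big)\,dx .
$$
Put $s=d(x,o_i)$. If $s\leq6R$, then $(p_i|p_j)_x\geq14R$ by~\eqref{partner:eq}, and the integrand has
norm at most $Ce^{-12R}$ by Lemma~\ref{P:lemma}--(3). If $s\geq6R$, then $g_{\tau_i}(x)$ and
$g_{\tau'}(x)$ are at least $s/2-C$ by~\eqref{growth:eq} and~\eqref{near:eq}, and the integrand has norm at
most $Ce^{2R-s/2}$ by Lemma~\ref{P:lemma}--(2). So the integral has norm at most $Ce^{-R}$, and
$$
\|(-1)^iu_i+(-1)^ju_j\|\leq C/R .
$$

\smallskip
The pairs of Step 2 are disjoint and contain all critical indices. We apply Step 3 to each pair and
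Step 1 to the remaining indices, and conclude by~\eqref{split:eq}.
\end{proof}

\subsection{Proof of Theorem~\ref{short:teo}}
Let $R_m=2^mR_0$, and let $T$ be the average of the maps $T_{R_m}$ for $0\leq m<N$. This is a natural chain
map. Since the $R_m$ form a geometric sequence, for every $D\geq0$ we have
$\sum_{20R_m>D}D/R_m\leq40$. Proposition~\ref{scale:prop} gives
$$
\|T(\sigma)\|\leq1+\frac CN\Big(\sum_m\frac1{R_m}+\sum_{20R_m>D(\sigma)}\frac{D(\sigma)}{R_m}\Big)
\leq1+\frac CN .
$$
It suffices to take the largest $N$ such that $4R_{N-1}+6\leq L$.\qed

\section{The simplicial volume of unimodular measures}\label{uni:sec}

\subsection{The fundamental cycle}
A finite signed Borel measure $\mu$ on $\X_0$ defines Radon measures $\mu_k$ on $\X_k$ by
$$
\int f\,d\mu_k=\int_{\X_0}\int_{X^k}f(X,x,y_1,\ldots,y_k)\,dy_1\cdots dy_k\,d\mu(X,x).
$$
We call $\mu$ \emph{unimodular} if it is nonnegative and $\mu_1$ is invariant under the exchange of the two
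marked points. In this case, by Fubini's theorem, each $\mu_k$ is invariant under all permutations of the
marked points. If $M=\Gamma\backslash X$ is pinched and has finite volume, then $(\mu_M)_k$ is the
push-forward of the volume measure of $\Gamma\backslash X^{k+1}$, so $\mu_M$ is unimodular.

For $f\in C_c(\X_k)$ we define $\partial f\in C_c(\X_{k-1})$ and $Sf\in C_c(\X_k)$ by applying $\partial$ and
$S$ to the density $f(X,\cdot)$, separately on each $X$. If $\mu$ is unimodular, the symmetry of the measures
$\mu_l$ gives
\begin{equation}\label{dens:eq}
\partial(f\mu_k)=(\partial f)\mu_{k-1},\qquad S(f\mu_k)=(Sf)\mu_k .
\end{equation}

Let $Z(X,y_0,\ldots,y_n)$ be defined by formula~\eqref{I:eq} with $k=n$, with $X$ in place of $Q$, and with
$\Phi_i(x)=\varphi_x(y_i)$. By Subsection~\ref{spaces:sub}, $Z$ is a continuous function supported in
$\X_n^2$. Moreover $\partial Z=\int_Xd\Phi_1\wedge\cdots\wedge d\Phi_n=0$.

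\begin{defn}
The \emph{fundamental cycle} of a unimodular measure $\mu$ is $z_\mu=Z\mu_n\in\C_n^2$. The \emph{simplicial
volume} of $\mu$ is
$$
\sv(\mu)=\inf\{\|z_\mu+\partial b\|\ :\ b\in\C_{n+1}\}.
$$
\end{defn}

\subsection{Two variational formulae}
For $\beta\in C_c(\X_{n+1})$ we set
$$
W_\beta=SZ+\partial\beta,\qquad
s_\beta(X,x)=\int_{X^n}|W_\beta(X,x,y_1,\ldots,y_n)|\,dy_1\cdots dy_n .
$$
The function $s_\beta$ is continuous on $\X_0$.

\begin{prop}\label{inf:prop}
For every unimodular $\mu$ we have $\sv(\mu)=\inf_\beta\int s_\beta\,d\mu$.
\end{prop}
\begin{proof}
By~\eqref{dens:eq}, $\int s_\beta\,d\mu=\|Sz_\mu+\partial(\beta\mu_{n+1})\|$. By Lemma~\ref{hom:lemma},
$Sz_\mu-z_\mu$ is a boundary, so $\sv(\mu)\leq\int s_\beta\,d\mu$.

For the converse, call a Borel set $A\subseteq\X_0$ \emph{saturated} if the condition $(X,x)\in A$ does not
depend on $x$. Such a set determines a subset $A_k$ of each $\X_k$, and $\mu_k(A_k)=0$ if $\mu(A)=0$.

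Let $b\in\C_{n+1}$. Saturated $\mu$--null sets are closed under countable unions, so one of them, say $A$,
maximizes $|b|(A_{n+1})$. Let $b'$ be the restriction of $b$ to the complement of $A_{n+1}$. Then $|b'|$
vanishes on $A'_{n+1}$ for every saturated $\mu$--null set $A'$. Restriction to the complements of the $A_k$
commutes with $\partial$ and fixes $z_\mu$, so
$$
\|Sz_\mu+\partial Sb'\|\leq\|z_\mu+\partial b'\|\leq\|z_\mu+\partial b\| .
$$

We claim that $Sb'$ is absolutely continuous with respect to $\mu_{n+1}$. Let $B$ be a $\mu_{n+1}$--null Borel
set, and let $v(X)$ be the volume of $\{\sigma\in X^{n+2}:(X,\sigma)\in B\}$. By the symmetry of $\mu_{n+2}$,
$$
\int v\,d\mu=\mu_{n+2}\{(X,x,\sigma):(X,\sigma)\in B\}=\mu_{n+2}\{(X,\sigma,x):(X,\sigma)\in B\}=0 .
$$
So the saturated set $\{v>0\}$ is $\mu$--null, and $v(X)=0$ for $|b'|$--almost every $(X,\sigma)$. Since each
$S(\sigma)$ has a density, we get $Sb'(B)=0$, as claimed.

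Therefore $Sb'$ is a norm limit of chains $\beta\mu_{n+1}$ with $\beta\in C_c(\X_{n+1})$, and
$\inf_\beta\int s_\beta\,d\mu\leq\|z_\mu+\partial b\|$.
\end{proof}

Let $\mathcal K$ be the convex set of continuous functions $c\colon\X_n\to[-1,1]$ such that $c(X,\cdot)$ is a
cocycle for every $X\in\HH$. The cocycle condition means exactly that $\langle c,\partial b\rangle=0$ for all
$b\in\C_{n+1}$. For $c\in\mathcal K$, the number $\langle c,z_\mu\rangle$ is the integral with respect to $\mu$
of the continuous function $\int_{X^n}(cZ)(X,x,y)\,dy$.

The next proposition is the place where Theorem~\ref{short:teo} is used.

\begin{prop}\label{sup:prop}
For every unimodular $\mu$ we have $\sv(\mu)=\sup_{c\in\mathcal K}\langle c,z_\mu\rangle$.
\end{prop}
\begin{proof}
The inequality $\geq$ is clear. Let $\varepsilon>0$, and choose $L\geq2$ and $T$ as in Theorem~\ref{short:teo},
so that $\|T(\sigma)\|\leq1+\varepsilon$ in degree $n$. The distance from $z_\mu$ to $\mathcal B^L$ is at least
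$\sv(\mu)$. By Lemma~\ref{closed:lemma}, the quotient $\C_n^L/\mathcal B^L$ is isometric to the dual of the
annihilator of $\mathcal B^L$ in $C(\X_n^L)$. So there is $c_0\in C(\X_n^L)$ which annihilates $\mathcal B^L$
and satisfies
$$
|c_0|\leq1,\qquad\langle c_0,z_\mu\rangle\geq\sv(\mu)-\varepsilon .
$$
Set $c(X,\sigma)=\langle c_0,T(\sigma)\rangle/(1+\varepsilon)$. This function is continuous on the whole of
$\X_n$, and $|c|\leq1$. For $b\in\C_{n+1}$ we have $T\partial b=\partial Tb\in\mathcal B^L$, so
$c\in\mathcal K$. By Lemma~\ref{hom:lemma} also $Tz_\mu-z_\mu$ lies in $\mathcal B^L$. Hence
$\langle c,z_\mu\rangle\geq(\sv(\mu)-\varepsilon)/(1+\varepsilon)$.
\end{proof}

\begin{cor}\label{cont:cor}
On the cone of unimodular measures, the function $\sv$ is additive, positively homogeneous and weak--$*$
continuous.
\end{cor}
\begin{proof}
By Proposition~\ref{inf:prop}, $\sv$ is an infimum of continuous linear functions, so it is positively
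homogeneous, superadditive and upper semicontinuous. By Proposition~\ref{sup:prop} it is also a supremum of
such functions, so it is subadditive and lower semicontinuous.
\end{proof}

\subsection{The case of manifolds}
The \emph{Lipschitz simplicial volume} $\|M\|_{\rm Lip}$ is defined like $\|M\|$, using only cycles whose
simplices have uniformly bounded Lipschitz constants. If $M$ is closed, then $\|M\|_{\rm Lip}=\|M\|$. Kim and
Kuessner~\cite{KK} proved that the same equality holds whenever $\|M\|_{\rm Lip}$ is finite and $M$ is the
interior of a compact manifold whose boundary components have amenable fundamental groups. By the Margulis
lemma, every noncompact pinched manifold of finite volume is such an interior.

\begin{prop}\label{man:prop}
If $M=\Gamma\backslash X$ is pinched and has finite volume, then $\sv(\mu_M)=\|M\|$. If $M$ is closed, then also
$\langle c,z_{\mu_M}\rangle=\langle c_M,[M]\rangle$ for every $c\in\mathcal K$.
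\end{prop}
\begin{proof}
For a Lipschitz singular simplex $\sigma$ in $X$, let $V(\sigma)$ be its tuple of vertices, and let
$J(\sigma)=I(\varphi\circ\sigma)$. Both $V$ and $J$ are chain maps. Integrating a compactly supported
$n$--form over a locally finite Lipschitz fundamental cycle $\zeta$ of $X$ is the same as integrating it over
$X$. By~\eqref{I:eq}, this gives
\begin{equation}\label{J:eq}
J(\zeta)=Z(X,\cdot).
\end{equation}

Let $\alpha$ be a fundamental cycle of $M$ of finite norm, with uniformly Lipschitz simplices, and let
$\widetilde\alpha$ be its $\Gamma$--invariant lift to $X$. The construction in Lemma~\ref{hom:lemma} gives an
equivariant homotopy $h$ between $V$ and $J$. The norm of $h(\sigma)$ and the size of its support are bounded in
terms of the Lipschitz constant of $\sigma$. By~\eqref{J:eq},
$$
V(\widetilde\alpha)=Z(X,\cdot)+\partial h(\widetilde\alpha).
$$
These $\Gamma$--invariant measures descend to finite measures on the quotients by $\Gamma$, supported on tuples
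of bounded diameter. Pushing them forward to $\X_n$ and $\X_{n+1}$, we see that $V(\widetilde\alpha)$ defines a
chain of the form $z_{\mu_M}+\partial b$ whose norm is at most $\|\alpha\|_1$. This proves the last assertion of
the statement, and shows that $\sv(\mu_M)\leq\|M\|_{\rm Lip}$.

For the reverse inequality, let $Y\subseteq X$ be the preimage of a maximal $1$--separated subset of $M$. Choose
a $\Gamma$--equivariant Borel map $\rho\colon X\to Y$ which moves points by at most $1$. For
$\beta\in C_c(\X_{n+1})$, consider
$$
\widetilde\alpha_\beta=\str\big(\rho_*W_\beta(X,\cdot)\big).
$$
This is a $\Gamma$--invariant, locally finite cycle with uniformly Lipschitz simplices. It descends to a cycle
$\alpha_\beta$ on $M$ with $\|\alpha_\beta\|_1\leq\int s_\beta\,d\mu_M$.

We check that $\alpha_\beta$ is a fundamental cycle. Let $\zeta$ be a locally finite smooth fundamental cycle of
$X$ whose simplices have diameter less than $1$, and let $\Psi=\str\circ\rho_*\circ S\circ J$. By~\eqref{J:eq},
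$\widetilde\alpha_\beta-\Psi(\zeta)$ is the boundary of the locally finite chain $\str(\rho_*\beta(X,\cdot))$.
The chain map $\Psi$ preserves the augmentation, and it takes simplices in a ball $B(x,1)$ to chains in
$B(x,4)$. Balls are convex, so geodesic coning gives a homotopy between $\Psi$ and the identity with the same
property. Thus $\Psi(\zeta)$ is homologous to $\zeta$ through a locally finite chain. Hence
$\widetilde\alpha_\beta$ has local degree one, and so does $\alpha_\beta$.

Proposition~\ref{inf:prop} now gives $\|M\|_{\rm Lip}\leq\sv(\mu_M)<\infty$. Therefore
$\sv(\mu_M)=\|M\|_{\rm Lip}=\|M\|$.
\end{proof}

\section{Proofs of Theorems~\ref{main:teo} and~\ref{univ:teo}}\label{proofs:sec}

\subsection{Proof of Theorem~\ref{main:teo}}
Let $\mathcal V\subseteq C(\X_0)^*$ be the space of signed measures $\nu$ such that $\nu_1$ is invariant under the
exchange of the marked points. It is weak--$*$ closed. If $\nu=\nu^+-\nu^-$ is the Jordan decomposition of
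$\nu\in\mathcal V$, then $(\nu^+)_1$ and $(\nu^-)_1$ are mutually singular, so they form the Jordan decomposition
of $\nu_1$. By uniqueness they are both invariant, so $\nu^+$ and $\nu^-$ are unimodular. Hence, by
Corollary~\ref{cont:cor}, $\sv$ extends to a linear functional $F$ on $\mathcal V$.

Let $\nu_j\to\nu$ in the unit ball of $\mathcal V$, which is weak--$*$ metrizable. Every subsequence has a further
subsequence along which $\nu_j^+$ and $\nu_j^-$ converge to unimodular measures $\mu$ and $\mu'$, with
$\nu=\mu-\mu'$. Along this subsequence, Corollary~\ref{cont:cor} gives
$$
F(\nu_j)=\sv(\nu_j^+)-\sv(\nu_j^-)\longrightarrow\sv(\mu)-\sv(\mu')=F(\nu).
$$
So $F$ is weak--$*$ continuous on the unit ball of $\mathcal V$. By the Krein--\v Smulian theorem its kernel is
weak--$*$ closed, and therefore $F$ is weak--$*$ continuous on $\mathcal V$. By the Hahn--Banach theorem for the
weak--$*$ topology, there is $s\in C(\X_0)$ such that $F(\nu)=\int s\,d\nu$ for every $\nu\in\mathcal V$.
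Proposition~\ref{man:prop} now yields
$$
\|M\|=\sv(\mu_M)=\int s\,d\mu_M=\int_Ms(\widetilde M,\widetilde x)\,dx .
$$
\qed

\subsection{Proofs of Corollaries~\ref{BS:cor} and~\ref{cut:cor}}
Corollary~\ref{BS:cor} follows by integrating $s$ against the measures $\mu_{M_j}/\Vol(M_j)$. The equality
$s(\mathbb H^n)=1/v_n$ is obtained by applying Theorem~\ref{main:teo} to a closed hyperbolic manifold, whose
simplicial volume is known by~\cite{Gromov,Thurston}.

We turn to Corollary~\ref{cut:cor}. Since $\X_0$ is compact and $s$ is continuous, there is $R$ such that the
values of $s$ on two pointed manifolds with isometric pointed $R$--balls differ by at most $\varepsilon$. Let $f$
be the isometry from $U$ onto an open subset of $M'$, and let $x\in V$. Geodesics of length at most $R$ starting
at $x$ stay in $U$, and $f$ takes them to geodesics. Through the exponential maps, $df_x$ thus identifies the
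$R$--balls of $(\widetilde M,\widetilde x)$ and $(\widetilde{M'},\widetilde{f(x)})$ isometrically. So the
integrals of $s$ over $V$ and over $f(V)$ differ by at most $\varepsilon\Vol(V)$. On the complements of $V$ and
$f(V)$ we use the bound $|s|\leq C$.\qed

\subsection{Proof of Theorem~\ref{univ:teo}}
We use the minimax theorem of Kneser and Fan (see~\cite{Sion}). It states that if $A$ is convex, $B$ is compact
and convex, and $f\colon A\times B\to\R$ is convex in the first variable and concave and upper semicontinuous in
the second, then $\inf_A\sup_Bf=\sup_B\inf_Af$.

Let $B$ be the set of unimodular probability measures. By Corollary~\ref{cont:cor}, the theorem applies to
$$
f_1(c,\mu)=\sv(\mu)-\langle c,z_\mu\rangle,\qquad f_2(\beta,\mu)=\int s_\beta\,d\mu-\sv(\mu),
$$
with $A=\mathcal K$ and $A=C_c(\X_{n+1})$ respectively. By Propositions~\ref{sup:prop} and~\ref{inf:prop}, in both
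cases the infimum over $A$ vanishes for every $\mu$. So there are $c$ and $\beta$ such that
$f_1(c,\mu)\leq\varepsilon$ and $f_2(\beta,\mu)\leq\varepsilon$ for all $\mu\in B$. We set $W=W_\beta$ and take
$\mu=\mu_M/\Vol(M)$. Both assertions now follow from Proposition~\ref{man:prop}, the fundamental cycle in (2)
being the cycle $\alpha_\beta$ constructed in its proof.\qed

\section{A counterexample}\label{ex:sec}

The proportionality principle holds for all closed Riemannian manifolds, with no assumption on the curvature. We
now show that Corollary~\ref{BS:cor} does not.

Let $X={\rm SL}(3,\R)/{\rm SO}(3)$, and let $N=\Gamma\backslash X$ be a closed oriented manifold, with
$\Gamma<{\rm SL}(3,\R)$. We have $\|N\|>0$ by~\cite{Bucher2}. Since $\Gamma$ is residually finite, there are finite
coverings $N_j\to N$ whose injectivity radii tend to infinity. Let $\gamma_j$ be a shortest closed geodesic of
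$N_j$, and let $\ell_j$ be its length. Balls of radius $\ell_j/2$ are embedded and $X$ has exponential growth, so
$\ell_j=O(\log\Vol(N_j))$.

For large $j$, the unit neighbourhood of $\gamma_j$ is diffeomorphic to $S^1\times D^4$. Let $M_j$ be obtained from
$N_j$ by replacing it with $D^2\times S^3$. We extend the metric over the new piece by giving $D^2$ the shape of a
hemisphere with boundary of length $\ell_j$, giving $S^3$ the round metric, and interpolating on a collar of
bounded width. The new piece has volume $O(\ell_j^2)$.

For fixed $R$, the $R$--neighbourhood of this piece has volume $o(\Vol(M_j))$. For large $j$, the $R$--balls centred
outside this neighbourhood are isometric to balls of $X$. They are simply connected, so they lift to
$\widetilde{M_j}$. Thus $M_j$ has the same Benjamini--Schramm limit as the constant sequence $N$.

On the other hand, $\pi_1(M_j)$ is the quotient of the lattice $\pi_1(N_j)$ by an infinite normal subgroup, so it is
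finite by Margulis' normal subgroup theorem~\cite{Margulis}. Therefore $\|M_j\|=0$ for all large
$j$~\cite{Gromov}, while $\|N\|/\Vol(N)>0$.

\end{document}
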